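\documentclass[a4paper,11pt,oneside]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\aL}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Rep}{Re}
\DeclareMathOperator{\Imp}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\hgt}{ht}
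\DeclareMathOperator{\Hess}{Hess}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{defn}{Definition}
\newtheorem{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{exmp}{Example}
\theoremstyle{remark}
\newtheorem{req}{Remark}

\title{\textbf{Invariant systems on locally symmetric spaces and the Miatello-Wallach conjecture}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the growth of solutions of invariant systems of differential equations between homogeneous vector bundles on quotients $\Gamma\backslash G/K$ of finite volume.
Miatello and Wallach conjectured that, in real rank at least two, the growth condition in the definition of automorphic forms is automatic.
We disprove this conjecture: it fails for all Siegel modular groups of degree at least two, and for some lattices it fails already for scalar eigenfunctions.
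On the other hand, we prove it for all irreducible lattices in non-simple groups and for all lattices in $SL(3,\R)$ and $SL(3,\C)$.
These cases follow from a Hartogs type estimate across horospheres, which also gives a solvability theorem on the quotient.
\end{abstract}

\tableofcontents

\section{Introduction}

By a classical theorem of Hartogs, a holomorphic function of at least two variables extends across compact holes.
Ehrenpreis \cite{Ehrenpreis} recognised this as a property of overdetermined systems with constant coefficients. It comes from solving the system with compact supports, which the Paley-Wiener-Schwartz theorem turns into a division problem.
Hartogs' theorem has an arithmetic counterpart, known as the Koecher principle \cite{Koecher}: a holomorphic Siegel modular form of degree at least two needs no growth condition at the cusps.
Andreotti and Grauert \cite{AG}, and Borel \cite{BorelPC}, showed that such arithmetic quotients are pseudoconcave.

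It is natural to ask how much of this remains true for invariant systems between homogeneous vector bundles on a symmetric space $X=G/K$ of non-compact type.
Olbrich and Palmirotta \cite{OP1} proved a Paley-Wiener-Schwartz theorem for sections in order to carry the Euclidean theory of systems over to $X$, and they applied it to solvability in \cite{OP2}.
For the systems which come from Harish-Chandra modules, solvability on $X$ is due to Kashiwara and Schmid (\cite{KS}, \cite{Kashiwara}).
The solutions of these systems which are invariant under a lattice $\Gamma\subset G$ and have moderate growth are the automorphic forms.
In real rank one the growth condition is indispensable, as the $j$-function and the Poincar\'e series of Niebur \cite{Niebur} and of Miatello and Wallach \cite{MW} show.
Miatello and Wallach conjectured in 1989 that it is redundant for irreducible lattices in higher rank, and they verified this for lattices coming from $SO(n,1)$ over number fields.
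Miller and Trinh \cite{MT} obtained partial results for scalar eigenfunctions on $SL(3,\Z)\backslash SL(3,\R)/SO(3)$, under additional hypotheses such as an a priori exponential bound.

Our aim is to show that the conjecture is false in general, and to prove it for large classes of lattices.
After stating it in Section~\ref{sect:Conj}, we construct counterexamples in Section~\ref{sect:Counter} (Thm.~\ref{thm:counter}).
They exist for every lattice in a simple Hermitian group of rank $r\geq2$ which has a rational boundary component of rank $r-1$, in particular for $Sp(2r,\Z)$. For $Sp(2r,\C)$ they exist even among functions on $\Gamma\backslash X$.\\
In Section~\ref{sect:Max}, we establish an asymptotic maximum principle for solutions (Prop.~\ref{prop:max}).
It leads, in Section~\ref{sect:Hartogs}, to a Hartogs type estimate across horospheres of $X$ (Thm.~\ref{thm:Hartogs}).
In Section~\ref{sect:Koecher}, we deduce the conjecture, for all bundles and all infinitesimal characters, if $G$ is not simple or is locally isomorphic to $SL(3,\R)$ or $SL(3,\C)$ (Thm.~\ref{thm:Koecher}).
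Thus it holds for $SL(3)$ over every number field, while for $Sp(2r)$ it holds exactly over the number fields with at least two archimedean places (Cor.~\ref{cor:fields}).
The remaining lattices in simple groups, among them $SL(n,\Z)$ for $n\geq4$, are not decided here.\\
The last Section~\ref{sect:Solv} returns to solvability, now on $\Gamma\backslash X$ (Thm.~\ref{thm:solv}).

The counterexamples are Poincar\'e series as in \cite{Niebur} and \cite{MW}, with a Fourier-Jacobi coefficient in place of a unipotent character. The corresponding differential equations for $Sp(4,\R)$ were studied by Hirano \cite{Hirano}.
For the positive results, the Paley-Wiener theorems do not apply directly, since horoballs are not compact.
Instead, we rescale a solution near a weighted maximum until it solves an equation with constant coefficients, in the spirit of H\"ormander's localisations at infinity (\cite{Hormander}, Chap.~10).
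We combine this with an inequality of Tr\`eves \cite{Treves} and with Hartogs' idea of applying a maximum principle to Taylor coefficients.

\section{On invariant systems and the Miatello-Wallach conjecture}\label{sect:Conj}

Let $G$ be a connected real semi-simple Lie group with finite center and without compact factors. Let $K$ be a maximal compact subgroup, $X=G/K$ and $o=eK$.
We write $\g=\kk\oplus\p$ for the Cartan decomposition and $\ZZ(\g)$ for the center of $\U(\g)$.
We fix an invariant metric on $X$ and extend the scalar product of $\p$ to a complex bilinear form $v\cdot w$ on $\p_\C$. Conjugation and real parts in $\p_\C$ refer to $\p$.
An element $q$ of $S(\p_\C)$ is viewed both as a polynomial on $\p_\C$ and as an operator $q(\partial)$, so that $q(\partial)e^{\zeta\cdot w}=q(\zeta)e^{\zeta\cdot w}$.

A finite-dimensional unitary representation $(\tau,E_\tau)$ of $K$ defines a homogeneous vector bundle $\E_\tau$. Its sections are the functions $f:G\to E_\tau$ with $f(gk)=\tau(k)^{-1}f(g)$, so $|f|$ is a function on $X$.
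Let $D\in\DD_G(\E_\tau,\E_\mu)$ be an invariant differential operator. Its transpose induces a $(\g,K)$-map
$$D^t:\U(\g)\otimes_{\U(\kk)}E_{\tilde\mu}\longrightarrow\U(\g)\otimes_{\U(\kk)}E_{\tilde\tau},$$
where the tilde denotes the dual (\cite{OP1}, Sect.~7, and \cite{OP2}, Sect.~2). If $W_D$ is its cokernel, then the kernel of $D$ on $C^\infty(X,\E_\tau)$ is $\Hom_{(\g,K)}(W_D,C^\infty(G))$.

\begin{defn}[Systems of Harish-Chandra type]
We say that $D$ is of Harish-Chandra type if $W_D$ is admissible.
\end{defn}

By Harish-Chandra's admissibility theorem, this means that an ideal of finite codimension in $\ZZ(\g)$ annihilates $W_D$.
Hence the components of the solutions of such systems are precisely the $K$-finite and $\ZZ(\g)$-finite smooth functions on $G$.
All solutions of $Df=0$ satisfy one fixed elliptic equation, given by a polynomial in the Casimir operator.

For a lattice $\Gamma\subset G$, we define the height $\hgt(x):=\dist(x,\Gamma o)$. A $\Gamma$-invariant section $f$ has \emph{moderate growth} if $|f|\leq Ce^{C\hgt}$ for some $C>0$.

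\begin{conj}[Miatello-Wallach \cite{MW}, see also \cite{MT}]\label{conj:MW}
Let $G$ have real rank at least two, and let $\Gamma\subset G$ be an irreducible lattice.
Then every $K$-finite and $\ZZ(\g)$-finite smooth function on $\Gamma\backslash G$ has moderate growth.
Equivalently, every $\Gamma$-invariant solution of a system of Harish-Chandra type has moderate growth.
\end{conj}

The statement is trivial for cocompact lattices. The others are arithmetic by Margulis' theorem \cite{Margulis}: up to commensurability and center, $\Gamma=\mathbf G(\Z)$ for a $\Q$-simple isotropic group $\mathbf G$ with Lie algebra of real points $\g$.

\subsubsection*{A normal form for the system}

For a homogeneous $p\in S(\p_\C)^K$, we consider the invariant differential operator
$$D_pf(g):=p(\partial_w)f(g\exp w)|_{w=0},\qquad w\in\p.$$

\begin{lem}\label{lem:normal}
Let $D$ be of Harish-Chandra type. There exist a $K$-representation $E$, elements $c_p\in\End_K(E)$, and an invariant differential operator $f\mapsto\tilde f$ from $\E_\tau$ to $\E$, such that for all $f\in\Ker D$ we have $|f|\leq C|\tilde f|$ and
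\begin{equation}\label{eq:system}
D_p\tilde f=c_p\tilde f\qquad\text{for all homogeneous }p\in S(\p_\C)^K.
\end{equation}
\end{lem}

\begin{proof}
Let $W_0\subset W_D$ be a finite sum of $K$-isotypic components which contains the image of $E_{\tilde\tau}$, and let $E$ be its dual.
If $f$ corresponds to the homomorphism $\phi$, we set $\tilde f(g)(v):=\phi(v)(g)$ for $v\in W_0$.
The symmetrisation of $p$ lies in $\U(\g)^K$ and therefore preserves $W_0$. We take for $c_p$ the transpose of its action.
\end{proof}

We shall use two standard facts.
First, the common zeros in $\p_\C$ of the homogeneous invariants of positive degree are the nilpotent elements \cite{KR}. For a nilpotent $\zeta$ we have $\zeta\cdot\zeta=0$, and hence
\begin{equation}\label{eq:null}
|\Imp\zeta|=|\Rep\zeta|,\qquad \zeta\cdot\Rep\zeta=|\Rep\zeta|^2.
\end{equation}
Secondly, the system \eqref{eq:system} contains an elliptic equation with analytic coefficients. By analytic regularity \cite{MN}, scaling and homogeneity, there are $\kappa,C>0$ with the following property.
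\begin{itemize}
\item[(AR)] A solution of \eqref{eq:system} which is bounded by $1$ on a ball $B_\delta(go)$, $\delta\leq1$, extends holomorphically to the ball of radius $\kappa\delta$ around $g$ in a complexification of $G$, and is bounded there by $C$.
\end{itemize}

\section{Poincar\'e series of non-moderate growth and some examples}\label{sect:Counter}

In this section, $G$ is simple of real rank $r\geq2$, with restricted root system $C_r$ or $BC_r$. The roots are $\pm e_i\pm e_j$, $\pm2e_i$ and possibly $\pm e_i$.
Let $H$ be the coroot of $2e_1$ and $a_t:=\exp(tH)$.
The non-negative eigenspaces of $\ad H$ define a maximal parabolic subgroup $P=MAN$ with $A=\{a_t\}$ and $\n=\n_1\oplus\n_2$, where the index is the eigenvalue.
The center $N_2=\exp\n_2$ of $N$ corresponds to the root $2e_1$. We write $\Gamma_P:=\Gamma\cap P$.

\begin{thm}[Counterexamples]\label{thm:counter}
\noindent
\begin{itemize}
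\item[(a)] Let $X$ be an irreducible Hermitian symmetric space of rank $r\geq2$. Let $\Gamma\subset G$ be a lattice such that $\Gamma\cap N$ is a lattice in $N$.
Then there are a character $\tau$ of $K$ and a $\Gamma$-invariant smooth section of $\E_\tau$ which is an eigenfunction of $\ZZ(\g)$ and does not have moderate growth.
\item[(b)] Let $G=Sp(2r,\C)$ with $r\geq2$, and let $\mathcal O$ be the ring of integers of an imaginary quadratic field.
Then, for a subgroup $\Gamma$ of finite index in $Sp(2r,\mathcal O)$, there is such an eigenfunction with trivial $\tau$.
\end{itemize}
In particular, Conj.~\ref{conj:MW} is false.
\end{thm}

Part (a) applies to $Sp(2r,\Z)$. It also applies to the lattices in $SO(2,n)$, $n\geq3$, given by rational quadratic forms with an isotropic plane, and to those in $SU(p,q)$, $p,q\geq2$, given by isotropic Hermitian forms over imaginary quadratic fields.

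\subsubsection*{A general construction}

In case (a), we put $J:=MN$. This group acts on the line $\n_2$ by signs, and it acts trivially since $G$ preserves the complex structure.
In case (b), $P$ is the stabiliser of a line in $\C^{2r}$, and $J$ denotes the stabiliser of a non-zero vector on it.
In both cases, $P$ is defined over $\Q$, the group $J$ contains $N$ and centralises $N_2$, and $G=JAK$. We define $t(ja_tk):=t$. This is a Lipschitz function on $X$.
Moreover, $\Gamma_P\subset J$. In case (a), this holds since $\Gamma_P$ normalises a lattice of $N$. In case (b), we arrange it by taking $\Gamma$ inside the principal congruence subgroup of level $3$.

\begin{prop}\label{prop:Poincare}
Let $\tau$ be a character of $K$. Suppose that $\Theta\neq0$ is a smooth function on $\Gamma_P\backslash G$ such that:
\begin{itemize}
\item[(i)] $\Theta(ja_tk)=\Theta(j)\tau(k)^{-1}$, and $\Theta$ transforms under left translation by $N_2$ by a non-trivial unitary character,
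\item[(ii)] $|\Theta(j)|\leq Ce^{C\hgt(jo)}$ for $j\in J$,
\item[(iii)] the space of functions $g\mapsto\Theta(g)\,b(t(g))$, $b\in C^\infty(\R)$, is stable under $\ZZ(\g)$.
\end{itemize}
Then there is a $\Gamma$-invariant section of $\E_\tau$ which is an eigenfunction of $\ZZ(\g)$ and does not have moderate growth.
\end{prop}

\begin{proof}
We have $\g=\mathrm{Lie}(J)+\aL+\kk$. Hence the elements of $\ZZ(\g)$ act on $b$ by ordinary differential operators whose coefficients are polynomials in $e^t$.
The Casimir element has the form
$$\Omega=\Omega_{\mathfrak m}+c\,(H^2-2\rho H)+2\sum_iX_i(X_i-K_i),\qquad c,\rho>0,$$
where $K_i\in\kk$ and $X_i$ runs through an orthogonal basis of $\n$ adapted to the grading.
At the point $ja_t$, a vector $X_i\in\n_l$ acts on $\Theta$ with the factor $e^{lt}$.
By (i), the sum of the $X_i^2$ with $X_i\in\n_2$ contributes a negative multiple of $e^{4t}$.
If we put $b=e^{\rho t}y$, the eigenvalue equation for $\Omega$ therefore becomes
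\begin{equation}\label{eq:ODE}
y''=(s^2+V)\,y,\qquad V(t)=v_1e^t+v_2e^{2t}+v_4e^{4t},\quad v_4>0,
\end{equation}
where $s^2$ parametrises the eigenvalue.
For $s>0$, there is a unique solution of the form $y=e^{st}y_0(e^t)$ with $y_0$ entire and $y_0(0)=1$.
The operators from $\ZZ(\g)$ commute with $\Omega$ and preserve series of this shape, up to normalisation. So
$$F(g):=\Theta(g)\,e^{\rho t(g)}y(t(g))$$
is an eigenfunction of $\ZZ(\g)$.

Take $s$ so large that $\Rep(s^2+V)>0$ on $\R$. Then $(|y|^2)''\geq2\Rep(s^2+V)|y|^2$.
Thus $|y|^2$ is convex, and it is increasing since it tends to $0$ at $-\infty$.
Since $\Rep V\to\infty$, the same inequality shows that $|y(t)|$ grows faster than every exponential as $t\to\infty$.

We now set
$$f(g):=\sum_{\gamma\in\Gamma_P\backslash\Gamma}F(\gamma g).$$
If $\gamma g=ja_tk$, then $\hgt(jo)\leq\hgt(go)+C|t|$. By (ii), for each $T$ we obtain
\begin{equation}\label{eq:major}
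|F(\gamma g)|\leq C_T\,e^{C\hgt(go)}e^{s't(\gamma g)}\qquad\text{if }t(\gamma g)\leq T,
\end{equation}
where $s'-s$ is independent of $s$.
For large $s'$, the Eisenstein series $\sum_\gamma e^{s't(\gamma g)}$ converges locally uniformly (\cite{HC}, Chap.~II). In particular, locally only finitely many terms have $t(\gamma g)>T$.
Hence, for large $s$, the series $f$ converges locally uniformly. By ellipticity it converges in $C^\infty$, so $f$ is an eigenfunction of $\ZZ(\g)$.

It remains to find its growth. Fix $j_0\in J$ with $\Theta(j_0)\neq0$, and let $g=j_0a_u$ with $u\geq0$. We claim that $t(\gamma g)\leq T$ for all $\gamma\notin\Gamma_P$, with $T$ independent of $u$.
Let $v\in\n_2$ be a rational vector. For a $K$-invariant norm we have
$$\|\Ad(g^{-1}\gamma^{-1})v\|=e^{-2t(\gamma g)}\|v\|.$$
By the Bruhat decomposition, $\Ad(\gamma^{-1})v$ is $P$-conjugate to a non-zero vector in the root space of a root $\pm2e_i$ different from $2e_1$. So it does not lie in $\n$.
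These vectors belong to a rational lattice, and $\n$ is rational. Hence their images in $\g/\n$ are bounded away from $0$.
Since $\Ad(a_u^{-1})$ does not decrease norms in $\g/\n$, the claim follows.

By \eqref{eq:major} and the Lipschitz property of $t$, we conclude that
$$f(j_0a_u)=\Theta(j_0)e^{\rho u}y(u)+O(e^{Cu}).$$
This grows faster than every exponential in $u$, whereas $\hgt(j_0a_uo)=O(1+u)$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:counter}]
(a) Write $\p_\C=\p^+\oplus\p^-$. Choose a non-zero bounded holomorphic automorphic form $\varphi$ for $\Gamma$ of positive weight (\cite{BB}, Sect.~5).
It is a function on $\Gamma\backslash G$ which is annihilated by $\p^-$ and transforms under $K$ by a non-trivial character $\tau^{-1}$.
If $\varphi$ were left $N_2$-invariant, it would be constant by Borel's density theorem.
So, for some character $\chi\neq1$ of $(\Gamma\cap N_2)\backslash N_2$, the coefficient
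$$\Phi(g):=\int_{(\Gamma\cap N_2)\backslash N_2}\varphi(ng)\chi(n)^{-1}\,dn$$
is not zero. It is bounded, left $\Gamma_P$-invariant and annihilated by $\p^-$.

The root spaces of $\pm2e_1$ generate a subgroup $G_1$ locally isomorphic to $SL(2,\R)$. The orbit $G_1o$ is a holomorphic disc. Let $e^\pm\in\p^\pm$ span its complexified tangent space at $o$.
For $j\in J$, the function $x\mapsto\Phi(jx)$ on $G_1$ transforms by $\chi$ on the left and by $\tau^{-1}$ on the right, and it is annihilated by $e^-$. This is a first order equation along $A$. Therefore
\begin{equation}\label{eq:sep}
\Phi(jx)=\Phi(j)\Phi_1(x),\qquad j\in J,\ x\in G_1,
\end{equation}
with a function $\Phi_1$ without zeros. Hence $\Theta(g):=\Phi(g)/\Phi_1(a_{t(g)})$ satisfies (i) and (ii).

For (iii), let $z\in\ZZ(\g)$, and let $\beta$ be a smooth function of $t(g)$.
The derivatives of $\beta$ at $ja_t$ do not depend on $j$. By the Leibniz rule and the equations satisfied by $\Phi$, we get
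$$z(\Phi\beta)(ja_t)=(u_t\Phi)(ja_t),$$
with $u_t\in S(\p^+)$ independent of $j$. Since $z$ and the jet of $\beta$ at $a_t$ are invariant under $K\cap M$, so is $u_t$.
Let $C_0$ be the central element of $\kk$ which acts on $\p^\pm$ by $\pm i$, and let $C_1$ be the corresponding element for $G_1$.
Then $C_0-C_1$ centralises $G_1$, so it lies in $\kk\cap\mathfrak m$.
Moreover, $\ad C_1$ is conjugate to $\frac i2\ad H$. Its eigenvalues are therefore $i\nu$ with $\nu\leq1$, and $\nu=1$ occurs only on $\C e^+$.
Thus $-i(C_0-C_1)$ acts on $\p^+$ with non-negative eigenvalues and with kernel $\C e^+$. It follows that $u_t$ is a polynomial in $e^+$. Now \eqref{eq:sep} gives (iii).

(b) Let $\omega$ be the Weil representation of the simply connected group $G\subset Sp(4r,\R)$ on $L^2(\C^r)$, and let $\varphi_0$ be the $K$-fixed Gaussian. With the rational normalisation of the additive character, the theta series
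$$\vartheta(g):=\sum_{x\in\mathcal O^r}(\omega(g)\varphi_0)(x)$$
has moderate growth and is invariant under a subgroup $\Gamma$ of finite index in $Sp(2r,\mathcal O)$ \cite{Weil}.
Write $x=(x_1,x')$. The group $N_2\cong\C$ acts by multiplication with a character depending on $x_1^2$, and $A$ acts by dilations of $x_1$.
The group $J$ acts on the restrictions to $x_1=1$ by the Schr\"odinger-Weil representation $\omega_1$ on $\mathcal S(\C^{r-1})$.
The terms with $x_1=\pm1$ form a Fourier coefficient of $\vartheta$ along $N_2$. Up to a non-vanishing function of $t$, this coefficient equals
$$\Theta(ja_tk):=\sum_{x'\in\mathcal O^{r-1}}(\omega_1(j)\varphi_0')(x'),$$
where $\varphi_0'$ is the Gaussian on $\C^{r-1}$. So $\Theta$ is left $\Gamma_P$-invariant and satisfies (i) and (ii), and $\Theta(e)>0$.

The group $J\cap K=Sp(r-1)$ is transitive on the spheres in $\C^{2r-2}$. In the Fock model of $\omega_1$, it therefore fixes only the constants, that is, the multiples of $\varphi_0'$.
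Hence the $K$-fixed vectors in the representation smoothly induced from $\omega_1$ are the functions $ja_tk\mapsto b(t)\omega_1(j)\varphi_0'$. They form a $\ZZ(\g)$-stable space. Summation over $x'$ gives (iii).

In both cases, Prop.~\ref{prop:Poincare} completes the proof.
\end{proof}

\begin{exmp}\label{exmp:Siegel}
Let $\Gamma=Sp(2r,\Z)$, so that $P$ is the Klingen parabolic subgroup. On the Siegel half-space, we write
$$Z=\begin{pmatrix}Z_1&z\\z^T&w\end{pmatrix},\quad w\in\C,\qquad y:=\frac{\det\Imp Z}{\det\Imp Z_1}.$$
Let $\phi(Z_1,z)e^{2\pi imw}$ be a non-zero Fourier-Jacobi coefficient of a cusp form of even weight $k$.
Up to a constant factor, the Laplacian of weight $k$ acts on $\phi\,e^{2\pi imw}b(y)$ through
$$y^2b''+\big((k-r+1)y-4\pi my^2\big)b'.$$
The series constructed above is
$$f=\sum_{\gamma\in\Gamma_P\backslash\Gamma}\Big(\phi(Z_1,z)\,e^{2\pi imw}\,y^s\,{}_1F_1(s;\,2s+k-r+1;\,4\pi my)\Big)\Big|_k\gamma,\qquad s\gg0.$$
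As $\Imp w\to\infty$, its invariant norm grows like $e^{2\pi my}$, up to a power of $y$.
Replacing $(Z_1,z,w)$ by $(Z_1,lz,l^2w)$ in the bracket, for $l=1,2,\dots$, is a translation by an element of $A$. It preserves the $\Gamma_P$-invariance and the infinitesimal character, and it replaces $m$ by $l^2m$.
So the joint eigenspace on $\Gamma\backslash X$ has infinite dimension.
\end{exmp}

\section{A maximum principle for solutions and its proof}\label{sect:Max}

From now on, we assume that one of the following conditions holds.
\begin{itemize}
\item[(A)] $\g=\g'\oplus\g''$ is the sum of two non-zero ideals. We write $v=v'+v''$ accordingly.
\item[(B)] $\g=\mathfrak{sl}(3,\R)$ or $\g=\mathfrak{sl}(3,\C)$. Then $\p_\C$ consists of the traceless complex $3\times3$ matrices, which are symmetric in the first case. We have $v\cdot w=\Tr(vw)$, and $\bar v$ is the adjoint matrix.
\end{itemize}

\subsubsection*{Pseudoconcave functions}

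We call $\eta\in\p$ \emph{admissible} if $\eta'\neq0$ and $\eta''\neq0$ in case (A), and if $\eta\neq0$ in case (B).
To a nilpotent $\zeta\in\p_\C$ with admissible real part, we attach a subspace $R(\zeta)\subset\p_\C$.
In case (A), we set $R(\zeta):=\C\zeta'+\C\zeta''$.
In case (B), $R(\zeta)$ is the set of nilpotent matrices in $\p_\C$ which commute with $\zeta$.
If $\zeta^2\neq0$, this is $\C\zeta+\C\zeta^2$. If $\zeta^2=0$, we choose a basis in which $\zeta=E_{13}$, and $R(\zeta)$ consists of the strictly upper triangular matrices in $\p_\C$. For symmetric matrices, we take the basis such that the bilinear form is antidiagonal.

\begin{defn}[Pseudoconcavity]\label{def:pc}
Let $\eta\in\p$, and let $Q$ be a real symmetric bilinear form on $\p$, extended bilinearly to $\p_\C$.
The pair $(\eta,Q)$ is pseudoconcave if $\eta$ is admissible and
$$Q(v,\bar v)<0$$
for all nilpotent $\zeta$ with $\Rep\zeta=\eta$ and all $0\neq v\in R(\zeta)$ with $v\cdot\eta=0$.
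A smooth function $\psi$ is pseudoconcave at $go$ if its gradient and Hessian at $go$, transported to $\p$ by $g^{-1}$, form such a pair.
\end{defn}

The relation $v\in R(\zeta)$ is closed, and $\zeta$ is bounded by \eqref{eq:null}. So pseudoconcavity is an open condition on $(\eta,Q)$.
It is preserved if we compose $\psi$ with a function of one variable with positive derivative.
For a unit vector $\eta\in\p$, we consider the horofunction
$$b_\eta(x):=\lim_{t\to\infty}\big(t-\dist(x,\exp(t\eta)o)\big).$$
It is smooth and $1$-Lipschitz. At $o$, it has gradient $\eta$ and Hessian $-|\ad\eta|$, where $|\ad\eta|$ is the non-negative square root of $(\ad\eta)^2$ on $\p$.

\begin{lem}\label{lem:horo}
If $\eta$ is admissible, then $b_\eta$ is pseudoconcave at $o$.
\end{lem}

\begin{proof}
It suffices to show that no non-zero $v\in R(\zeta)$ commutes with $\eta=\Rep\zeta$.
In case (A), such a $v$ would give, say, $[\zeta',\eta']=0$. Then $\zeta'$ would be both semi-simple and nilpotent, hence zero. This contradicts $\eta'\neq0$.

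In case (B), $v$ would commute with $\zeta$ and with its adjoint $\bar\zeta=2\eta-\zeta$.
Since $\zeta$ is not normal, $\C^3$ contains an irreducible subspace of dimension at least two for the $*$-algebra generated by $\zeta$. So $\C^3$ is multiplicity free, and the commutant contains no non-zero nilpotent matrix.
\end{proof}

The next lemma is a form of Tr\`eves' inequality \cite{Treves}.

\begin{lem}\label{lem:Treves}
Let $Q$ be a real quadratic form on the real vector space $\p_\C$, and let $Q_0$ be the bilinear form given by its restriction to $\p$.
Let $R\subset\p_\C$ be a complex subspace with $Q_0(v,\bar v)<0$ for $0\neq v\in R$.
Let $h$ be an entire function on $\p_\C$ with $|h(w)|\leq Ce^{Q(w)/2+C|w|}$.
If $q(\partial)h=0$ for some non-zero $q\in S(R)$, then $h=0$.
\end{lem}

\begin{proof}
Add to $Q_0$ a small positive multiple of the scalar product, keeping the negativity on $R$.
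By Cauchy's estimates, $h_0(u):=e^{-Q_0(u,u)/2}h(u)$ is then a Schwartz function on $\p$.
The operators $a_v:=v\cdot\partial+Q_0(v,u)$, $v\in R$, commute with each other, and we have $q(a)h_0=0$.
Their adjoints in $L^2(\p)$ satisfy $[a_v^*,a_{v_1}]=-2Q_0(v_1,\bar v)$.
Choose a basis of $R$ such that $[a_i^*,a_j]=\delta_{ij}$. Then the Leibniz rule gives
$$0=\|q(a)h_0\|^2=\sum_\alpha\frac1{\alpha!}\,\|q^{(\alpha)}(a)^*h_0\|^2.$$
One of the derivatives $q^{(\alpha)}$ is a non-zero constant. Hence $h_0=0$.
\end{proof}

\subsubsection*{The maximum principle}

The points $g\exp(iY)o$, with $g\in G$ and small $Y\in\p$, form a tube around $X$ in its complexification.
For a holomorphic section $f$ on a part of the tube, $|f(g\exp iY)|$ is a function of this point, which we denote by $|f|$.
For a real function $\psi$ on an open subset of $X$ and $B>0$, we put
$$\Psi(g\exp(iY)o):=\psi(go)+B|Y|^2.$$

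\begin{prop}[Asymptotic maximum principle]\label{prop:max}
Let $\psi$ be smooth near a compact set $S\subset X$ and pseudoconcave on $S$, and let $C_0>0$.
For every sufficiently large $B$ and every small $\delta>0$, there exists $\ell_0$ with the following property.

Let $\ell\geq\ell_0$ and $z=g\exp(iY)$, where $go\in S$ and $B|Y|^2\leq C_0$.
Let $f$ be a holomorphic solution of \eqref{eq:system} on the $\delta$-neighbourhood of $zo$.
If $|f|e^{-\ell\Psi}$ attains its maximum over this neighbourhood at $zo$, then $f(z)=0$.
\end{prop}

\begin{proof}
\emph{Step 1: The choice of $B$.}
For small $w\in\p_\C$, write $\exp(iY)\exp(w)=\exp(u_1)\exp(iY_1)k_1$, with $u_1,Y_1\in\p$ and $k_1\in K_\C$ close to $e$. Then
$$\Psi(z\exp(w)o)=\psi(g\exp(u_1)o)+B|Y_1|^2=\Psi(zo)+\Rep(\zeta_z\cdot w)+\tfrac12Q_z(w)+O(|w|^3).$$
This defines $\zeta_z\in\p_\C$ and a real quadratic form $Q_z$.
The pair $(u_1,Y_1)$ depends smoothly on $(Y,w)$. It equals $(0,Y)$ for $w=0$, and it equals $(w,0)$ for $Y=0$ and real $w$. Its differential in $w$ at $w=0$ is $(\Rep w,\Imp w)+O(|Y|)$.
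Therefore
$$\Rep\zeta_z-\nabla\psi,\qquad\Imp\zeta_z+2BY,\qquad Q_z|_\p-\Hess\psi$$
are all $O(|Y|+B|Y|^2)$, with constants independent of $B$.

Suppose that $\zeta_z$ is nilpotent and $B|Y|^2\leq C_0$. Then $\Rep\zeta_z$ is bounded, and so is $B|Y|$ by \eqref{eq:null}. Hence the three errors are $O(1/B)$.
By openness, we can fix $B$ so large that $(\Rep\zeta_z,Q_z|_\p)$ is pseudoconcave for all such $z$.

\medskip\noindent
\emph{Step 2: Rescaling.}
Assume that the assertion fails for sequences $\ell_n\to\infty$, $z_n$ and $f_n$, normalised by $|f_n(z_n)|=1$.
We pass to subsequences without further comment. So $z_n\to z$, $\zeta_n:=\zeta_{z_n}\to\zeta:=\zeta_z$ and $Q_{z_n}\to Q:=Q_z$.
Set $\eps_n:=\ell_n^{-1/2}$ and
$$h_n(w):=e^{-\zeta_n\cdot w/\eps_n}\,f_n(z_n\exp(\eps_nw)).$$
The maximum property gives $|h_n(w)|\leq(1+o(1))e^{Q(w)/2}$, locally uniformly.
By Montel's theorem, $h_n$ converges to an entire function $h$ with $|h(0)|=1$ and $|h|\leq e^{Q/2}$.

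Since $[\p,\p]\subset\kk$, we have
$$\exp(\eps y)\exp(\eps w)=\exp\big(\eps(y+w)+O(\eps^3)\big)\,k,\qquad k=e+O(\eps^2)\in K_\C,$$
for bounded $y,w\in\p_\C$. It follows that
$$f_n(z_n\exp(\eps_ny)\exp(\eps_nw))=e^{\zeta_n\cdot(y+w)/\eps_n}\big(h_n(y+w)+r_n(y,w)\big).$$
Here $r_n$ is holomorphic, $r_n=O(\eps_n)$ locally uniformly, and $r_n(y,0)=0$.
Let $p$ be a homogeneous invariant of degree $m\geq2$. We apply $\eps_n^mp(\partial_w)$ at $w=0$ and use \eqref{eq:system}. This gives
$$p(\zeta_n+\eps_n\partial_w)\big(h_n(y+w)+r_n(y,w)\big)\big|_{w=0}=\eps_n^{2m}c_ph_n(y).$$
The constant term $p(\zeta_n)$ does not see $r_n$. Hence, locally uniformly,
\begin{equation}\label{eq:limit}
p(\zeta_n+\eps_n\partial)h_n=O\big(\eps_n^2|\nabla p(\zeta_n)|+\eps_n^3\big).
\end{equation}
In particular, $p(\zeta)=0$ for all such $p$. There are no invariants of degree one, so $\zeta$ is nilpotent.
Put $\eta:=\Rep\zeta$ and
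$$R:=\{v\in R(\zeta)\;|\;v\cdot\eta=0\}.$$
By Step 1, the pair $(\eta,Q|_\p)$ is pseudoconcave.
In view of Lem.~\ref{lem:Treves}, we reach a contradiction once we show that $h$, possibly multiplied by an exponential, is annihilated by a non-zero element of $S(R)$.

\medskip\noindent
\emph{Step 3: Case (A).}
We apply \eqref{eq:limit} to $p(\theta)=\theta'\cdot\theta'$.
Evaluation at $0$ shows that $\zeta_n'\cdot\zeta_n'=O(\eps_n)$. After division by $\eps_n$, we obtain $(\zeta'\cdot\partial+c')h=0$ for some $c'\in\C$.
Likewise, $(\zeta''\cdot\partial+c'')h=0$.
By \eqref{eq:null}, applied to each factor, the non-zero vector $v:=|\eta''|^2\zeta'-|\eta'|^2\zeta''$ lies in $R$. It satisfies $(v\cdot\partial+c)h=0$ for some $c$, as required.

\medskip\noindent
\emph{Step 4: Case (B).}
In the same way, $p_2(\theta)=\Tr\theta^2$ gives $\Tr\zeta_n^2=O(\eps_n)$.
Since $\zeta\cdot\eta\neq0$, there is a bounded sequence $s_n$ such that $\zeta_n+\eps_ns_n\eta$ is a zero of $p_2$.
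We replace $\zeta_n$ by this point and $h_n$ by $e^{-s_n\eta\cdot w}h_n$. This preserves \eqref{eq:limit} and multiplies $h$ by an exponential. We now have
\begin{equation}\label{eq:CH}
(\zeta\cdot\partial)h=0,\qquad\Tr\zeta_n^2=0,\qquad\zeta_n^3=d_n\,\mathrm{Id},\quad d_n:=\det\zeta_n,
\end{equation}
the last identity by the Cayley-Hamilton theorem.
Choose $a_n\in\C$ such that $v_n:=\zeta_n^2-a_n\zeta_n\in\p_\C$ satisfies $v_n\cdot\eta=0$.
We combine \eqref{eq:limit} for $\frac13\Tr\theta^3$ with $-\frac{a_n}2$ times \eqref{eq:limit} for $p_2$. With $q_\zeta(\theta):=\Tr(\zeta\theta^2)$, the result is
\begin{equation}\label{eq:cubic}
\big(d_n+\eps_n\,v_n\cdot\partial+\eps_n^2\,q_{\zeta_n}(\partial)\big)h_n=O\big(\eps_n^2(|\zeta_n^2|+|a_n|+\eps_n)\big).
\end{equation}
If $\zeta^2\neq0$, then $v_n$ converges to a non-zero $v\in R$. Dividing by $\eps_n$, we get $(v\cdot\partial+c)h=0$, and we are done.

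Let $\zeta^2=0$. Then $a_n\to0$, and the right-hand side of \eqref{eq:cubic} is $o(\eps_n^2)$.
Put $N_n:=\max(|v_n|,\eps_n)$, so that $N_n\to0$. Evaluation at $0$ gives $d_n=O(\eps_nN_n)$. After division by $\eps_nN_n$, we obtain
\begin{equation}\label{eq:quad}
\big(c+v\cdot\partial+b\,q_\zeta(\partial)\big)h=0,\qquad v=\lim\frac{v_n}{N_n},\quad b=\lim\frac{\eps_n}{N_n},\quad(v,b)\neq(0,0).
\end{equation}
Clearly, $v$ commutes with $\zeta$ and $v\cdot\eta=0$. We claim that $v$ is nilpotent.
By \eqref{eq:CH}, we have
$$\zeta_nv_n=d_n\,\mathrm{Id}-a_nv_n-a_n^2\zeta_n,$$
so $a_n=O(N_n^{1/2})$.
The eigenvalues of $\zeta_n$ have modulus $|d_n|^{1/3}=O(N_n^{2/3})$. Hence those of $v_n$ are $O(N_n^{4/3}+N_n^{7/6})=o(N_n)$. This proves the claim, so $v\in R$.

Finally, in the basis with $\zeta=E_{13}$ we have
$$\zeta\cdot\theta=\theta_{31},\qquad q_\zeta(\theta)=\theta_{32}\theta_{21}+\theta_{31}(\theta_{11}+\theta_{33}).$$
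The linear forms $\theta_{21}$ and $\theta_{32}$ on $\p_\C$ are given by elements of $R(\zeta)$ which are not multiples of $\zeta$. For symmetric matrices, both are given by $\frac12(E_{12}+E_{23})$.
Since $R(\zeta)=\C\zeta\oplus R$, the polynomial $q_\zeta$ is congruent modulo $\zeta$ to a non-zero element of $S^2(R)$.
As $(\zeta\cdot\partial)h=0$, equation \eqref{eq:quad} shows that a non-zero element of $S(R)$ annihilates $h$. This completes the proof.
\end{proof}

\section{A Hartogs type estimate across horospheres}\label{sect:Hartogs}

\begin{thm}[Hartogs estimate for sections]\label{thm:Hartogs}
Assume (A) or (B), and let $D$ be of Harish-Chandra type.
Let $\mathcal A\subset\p$ be a compact set of admissible unit vectors, and let $T>0$.
Then there exist $R,C>0$ such that
$$|f(o)|\leq C\sup\{|f(y)|\;|\;\dist(y,o)\leq R,\ b_\eta(y)\leq-T\}$$
for all $\eta\in\mathcal A$ and all $f\in C^\infty(X,\E_\tau)$ with $Df=0$.
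\end{thm}

Thus a solution is controlled inside a horoball by its values on a compact set outside.

\begin{proof}
By Lem.~\ref{lem:normal} and interior elliptic estimates, it suffices to treat solutions of \eqref{eq:system}.
We first fix $\eta$ and prove the estimate for one small value of $T$.

By Lem.~\ref{lem:horo} and openness, there are $\epsilon,\varrho\in(0,\frac14)$ such that
$$\tilde b:=b_\eta+\epsilon\dist(\cdot,o)^2$$
is pseudoconcave on the closed ball $\overline B_\varrho(o)$.
For a solution $f$, we consider the Taylor coefficients
$$f_\ell(g):=\frac1{\ell!}\frac{d^\ell}{dt^\ell}\Big|_{t=0}f(\exp(t\eta)g).$$
They are again solutions, since the system is left invariant.
By (AR) and Cauchy's estimates, after decreasing $\kappa\leq1$, the following holds. If $go\in\overline B_\varrho(o)$ and $|f|\leq1$ on $B_d(go)$ with $d\leq\varrho$, then
\begin{equation}\label{eq:Cauchy}
|f_\ell(g\exp iY)|\leq C(\kappa d)^{-\ell}\qquad\text{for }|Y|\leq\kappa d.
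\end{equation}
We set
$$\varrho_0:=\kappa\epsilon\varrho^2,\qquad\delta:=\varrho_0/10,\qquad L:=\{y\in\overline B_{2\varrho}(o)\;|\;b_\eta(y)\leq-\delta\},$$
and assume that $|f|\leq1$ on $L$.

Let $s:=-\delta-\tilde b$. At a point $x=go\in\overline B_\varrho(o)$ with $s(x)>0$, the estimate \eqref{eq:Cauchy} holds with
$$d=d(x):=s(x)+\epsilon\dist(x,o)^2,$$
because $b_\eta$ is $1$-Lipschitz.
The point $x_0:=\exp(-2\delta\eta)o$ satisfies $s(x_0)\geq\delta/2$.
Put $\psi:=\sigma/s$ with $\sigma:=\frac\delta2\log2$. This function is pseudoconcave where $s>0$, and $e^{\psi(x_0)}\leq2$.
Choose $0<s_0<\delta/2$ such that $e^{-\sigma/s_0}\leq\kappa s_0/\varrho_0$, and consider the compact sets
$$S:=\{x\in\overline B_\varrho(o)\;|\;s(x)\geq s_0\},\qquad\mathcal T:=\{g\exp(iY)o\;|\;go\in S,\ |Y|\leq\kappa s_0\}.$$
By \eqref{eq:Cauchy}, we have
$$|f_\ell|e^{-\ell\Psi}\leq C\Lambda^\ell\quad\text{on }\mathcal T,\qquad\text{where }\Lambda:=\frac{e^{-\Psi}}{\kappa\,d(go)}.$$

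For large $B$, we have $\Lambda\leq1/\varrho_0$ on the boundary of $\mathcal T$.
Indeed, where $\dist(go,o)=\varrho$, this follows from $d\geq\epsilon\varrho^2$. Where $s=s_0$, it follows from the choice of $s_0$. Where $|Y|=\kappa s_0$, it holds once $B$ is large.
So $\{\Lambda\geq2/\varrho_0\}$ is a compact subset of the interior of $\mathcal T$. On this subset, $B|Y|^2\leq C_0:=\log(\varrho_0/\kappa s_0)$, and $C_0$ does not depend on $B$.

We fix $B$ as in Prop.~\ref{prop:max}.
If the maximum of $|f_\ell|e^{-\ell\Psi}$ on $\mathcal T$ were larger than $C(2/\varrho_0)^\ell$, it would be attained in this compact subset. This is impossible for $\ell\geq\ell_0$, where $\ell_0$ does not depend on $f$. Hence
$$|f_\ell(x_0)|\leq C(4/\varrho_0)^\ell,\qquad\ell\geq\ell_0.$$
The terms with $\ell<\ell_0$ are bounded by \eqref{eq:Cauchy}.
The function $t\mapsto f(\exp((t-2\delta)\eta))$ is real analytic on $\R$, and its Taylor series at $0$ converges for $|t|<\varrho_0/4$. Evaluating at $t=2\delta=\varrho_0/5$, we obtain
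$$|f(o)|\leq C'\sup_L|f|.$$

For $\eta_1$ close to $\eta$, we have $b_{\eta_1}\leq-\delta/2$ on $L$. By compactness, the assertion therefore holds on all of $\mathcal A$ for some $T=T_0>0$.
Finally, the parabolic subgroup attached to $\eta$ is transitive on $X$, and its elements satisfy $b_\eta(py)=b_\eta(po)+b_\eta(y)$.
Applying the estimate repeatedly to translates of $f$, we obtain it for every multiple of $T_0$.
\end{proof}

\section{On the Koecher principle for sections and its proof}\label{sect:Koecher}

\begin{thm}[Koecher principle for sections]\label{thm:Koecher}
Suppose that $\g$ is not simple, or that $\g=\mathfrak{sl}(3,\R)$ or $\g=\mathfrak{sl}(3,\C)$.
Then Conj.~\ref{conj:MW} holds for every irreducible lattice $\Gamma\subset G$.
\end{thm}

We may assume that $\Gamma$ is not cocompact, hence arithmetic. We recall what we need from reduction theory (\cite{Borel}, Sect.~12--15).
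Let $P=NMA$ now denote the Langlands decomposition of a minimal rational parabolic subgroup, with $\aL\subset\p$ of dimension equal to the $\Q$-rank. Let $\overline{\aL^+}$ be the closed positive chamber, and let $a(p)$ be the $A$-component of $p\in P$.
Then $\Gamma\cap NM$ is cocompact in $NM$.
The space $X$ is covered by the $\Gamma$-translates of finitely many Siegel sets $\omega\exp(\overline{\aL^+})o$, for suitable groups $P$ and compact sets $\omega\subset P$.
For a unit vector $\eta\in\overline{\aL^+}$ and $p\in P$, we have $b_\eta(po)=\eta\cdot\log a(p)$.

The following lemma contains a special case of Siegel's conjecture on the distance in Siegel sets (see \cite{Ji}). We include the short proof.

\begin{lem}\label{lem:red}
Every non-zero $\eta\in\aL$ is admissible.
Moreover, there is $T>0$ with the following property.
Let $R>0$ and $g=p\exp(H)$, where $p\in\omega$, $H\in\overline{\aL^+}$ and $|H|\geq R^2$. Put $\eta:=H/|H|$. Then
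$$\hgt(gy)\leq\hgt(go)-1\qquad\text{whenever }\dist(y,o)\leq R\text{ and }b_\eta(y)\leq-T.$$
\end{lem}

\begin{proof}
The group $\mathbf G$ is obtained by restriction of scalars from an absolutely simple group over a number field. A maximal $\Q$-split torus embeds diagonally into the archimedean factors. Since $\aL$ is conjugate to its Lie algebra, $\aL$ projects injectively to every simple ideal of $\g$. This proves the first assertion.

Let $\eta$ point along an edge of the chamber. Then $b_\eta(xo)=-c\log\|x^{-1}v\|+c'$ for $x\in G$, where $c>0$ and $v$ is a rational highest weight vector in a rational representation.
The vectors $\gamma^{-1}v$ lie in a lattice, so $b_\eta$ is bounded above on $\Gamma o$.
By linearity in $\eta$, this holds uniformly for all unit vectors in $\overline{\aL^+}$.
As $b_\eta$ is $1$-Lipschitz, we get
$$\hgt(go)\geq b_\eta(go)-\sup_{\Gamma o}b_\eta\geq|H|-C.$$

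Next, write $y=p_1o$ with $p_1\in P$, and set $H_1:=\log a(p_1)$. Then $|H_1|\leq R$ and $\eta\cdot H_1=b_\eta(y)$.
Modulo $\Gamma\cap NM$, the element $gp_1$ equals $p_2\exp(H+H_1)$, with $p_2$ in a compact set which does not depend on $R$. Therefore
$$\hgt(gy)\leq|H+H_1|+C\leq|H|+b_\eta(y)+\frac{R^2}{2|H|}+C.$$
So we can take $T=2C+2$.
\end{proof}

\begin{proof}[End of the proof of Thm.~\ref{thm:Koecher}]
Let $D$ be of Harish-Chandra type, and let $f$ be a $\Gamma$-invariant solution.
We apply Thm.~\ref{thm:Hartogs}, with $T$ from Lem.~\ref{lem:red} and with $\mathcal A$ the set of unit vectors in the finitely many chambers, to the translates $f(g\,\cdot)$.
This gives $t_0$ and $C$, independent of $f$, such that
\begin{equation}\label{eq:step}
|f(x)|\leq C\sup\{|f(y)|\;|\;\hgt(y)\leq\hgt(x)-1\}\qquad\text{if }\hgt(x)\geq t_0.
\end{equation}
The set $S_0:=\{\hgt\leq t_0\}$ is compact modulo $\Gamma$.
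By iteration, we obtain $|f(x)|\leq C^{\hgt(x)+1}\sup_{S_0}|f|$, where we may assume $C\geq1$. Hence $f$ has moderate growth.
\end{proof}

Together with Thm.~\ref{thm:counter}, this gives the following.

\begin{cor}\label{cor:fields}
Let $F$ be a number field with ring of integers $\mathcal O_F$.
\begin{itemize}
\item[(a)] Conj.~\ref{conj:MW} holds for all subgroups of finite index in $SL(3,\mathcal O_F)$.
\item[(b)] For $r\geq2$, it holds for all subgroups of finite index in $Sp(2r,\mathcal O_F)$ if, and only if, $F$ has at least two archimedean places. \qed
\end{itemize}
\end{cor}

\section{Invariant differential operators on the quotient}\label{sect:Solv}

We denote by $C^\infty(\Gamma\backslash X,\E_\tau)$ the Fr\'echet space of $\Gamma$-invariant smooth sections. Its dual $C^{-\infty}_c(\Gamma\backslash X,\E_{\tilde\tau})$ is the space of compactly supported distributional sections on the quotient.
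We use the theorem of Kashiwara and Schmid (\cite{KS}, \cite{Kashiwara}; see \cite{OP2}, Sect.~2.2, for this formulation). It says that the image of an operator of Harish-Chandra type on $C^\infty(X,\E_\tau)$ is the kernel of another invariant differential operator. In particular, this image is closed.

\begin{thm}[Solvability on the quotient]\label{thm:solv}
Let $G$ and $\Gamma$ be as in Thm.~\ref{thm:Koecher}, and let $D\in\DD_G(\E_\tau,\E_\mu)$ be of Harish-Chandra type. Then
$$D:C^\infty(\Gamma\backslash X,\E_\tau)\longrightarrow C^\infty(\Gamma\backslash X,\E_\mu)$$
has closed range, and its kernel is a finite-dimensional space of automorphic forms. Consequently:
\begin{itemize}
\item[(a)] For $T\in C^{-\infty}_c(\Gamma\backslash X,\E_{\tilde\tau})$, the equation $D^tU=T$ has a compactly supported distributional solution if, and only if, $T$ annihilates these automorphic forms.
\item[(b)] The equation $Df=f_0$ has a smooth solution on $\Gamma\backslash X$ if, and only if, $f_0$ is annihilated by all compactly supported solutions of $D^tU=0$.
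\end{itemize}
\end{thm}

\begin{proof}
By the open mapping theorem on $X$, we can write every $f\in C^\infty(X,\E_\tau)$ as $f=f_1+f_2$ with $Df_2=0$, such that a prescribed semi-norm of $f_1$ is bounded by a fixed semi-norm of $Df$.
We apply Thm.~\ref{thm:Hartogs} to $f_2$. It follows that \eqref{eq:step} holds for all $\Gamma$-invariant smooth sections $f$, if we add on the right a $C^m$-norm of $Df$ on a ball of fixed radius around $x$. For cocompact $\Gamma$, we simply take $S_0=X$.
The same decomposition and elliptic estimates bound the derivatives of $f$ at a point by the nearby values of $f$ and a semi-norm of $Df$.

Hence every semi-norm of $f\in C^\infty(\Gamma\backslash X,\E_\tau)$ is bounded by a multiple of $\sup_{S_0}|f|$ plus a semi-norm of $Df$.
In other words, $f\mapsto(f|_{S_0},Df)$ is a topological embedding. Its first component is a compact operator into the continuous sections on $\Gamma\backslash S_0$.
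By Schwartz's theorem on compact perturbations \cite{Schwartz}, $D$ has finite-dimensional kernel and closed range.
The kernel consists of automorphic forms by Thm.~\ref{thm:Koecher}. The assertions (a) and (b) follow from the closed range theorem.
\end{proof}

\begin{req}
By Example~\ref{exmp:Siegel}, the kernel can have infinite dimension for $\Gamma=Sp(2r,\Z)$. The range of $D^t$ on compactly supported distributions then has infinite codimension.
Thus Thm.~\ref{thm:solv} does not extend to all lattices of higher rank.
\end{req}

\end{document}
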